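\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{open}{Open Problem}[section]

\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\EDGE}{EDGE}
\newcommand{\rkp}{\operatorname{rank}_+}
\newcommand{\dft}[1]{\textbf{\emph{#1}}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\poly}{\mathsf{P}}

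\title{Bipartite Stable Sets Require Nearly Quadratic Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stable set polytope of an $n$-vertex bipartite graph is described by $O(n^2)$ linear inequalities. With auxiliary variables, $O(n^2/\log n)$ inequalities always suffice, and Aprile, Faenza, Fiorini, Huynh and Macchia showed in 2017 that $\Omega(n\log n)$ are sometimes needed. The correct order of growth was left open. For the closely related edge polytope, Hrube\v{s} and Talebanfard raised the question of whether $O(n^c)$ inequalities always suffice for some $c<2$.

We show that the correct exponent is $2$: there are bipartite graphs whose stable set polytopes have extension complexity $n^{2-o(1)}$. The same bound holds for (A)~edge polytopes and (B)~order polytopes. Moreover, (C)~for every $\e>0$, a lower bound of $n^{2-\e}$ holds even for relaxations that approximate the stable set polytope within a constant factor $1+\gamma$, where $\gamma>0$ depends only on $\e$. Our graphs are disjointness graphs of random sparse sets. The proof embeds a promise disjointness problem of constant size into their slack matrices.
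\end{abstract}

\paragraph{Keywords:} extension complexity; stable set polytope; bipartite graph; nonnegative rank; set disjointness.

\section{Introduction}\label{sec:intro}

In the Stable Set Problem we are given a graph with weights on its vertices, and we seek a heaviest \dft{stable set}, that is, a set of pairwise nonadjacent vertices. On bipartite graphs this is a textbook application of linear programming. The convex hull of the stable sets is cut out by the bounds $0\le x_w\le1$ and by one inequality $x_u+x_v\le1$ for each edge $uv$. For a dense graph on $n$ vertices, this amounts to $\Theta(n^2)$ inequalities.

Auxiliary variables can shorten such a description considerably. For example, all edge inequalities of a complete bipartite graph can be replaced by $x_u\le z\le 1-x_v$, with a single new variable $z$. The least number of inequalities needed when auxiliary variables are allowed is the \dft{extension complexity} of the polytope~\cite{Yannakakis91}. It is exponential for the stable set polytopes of some graphs~\cite{FMPTW15}. How large can it be for bipartite graphs?

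Fiorini, Kaibel, Pashkovich and Theis~\cite{FKPT13} used coverings by complete bipartite graphs to prove an upper bound of $O(n^2/\log n)$ for the \dft{edge polytope}, the convex hull of the edges of a graph. Aprile, Faenza, Fiorini, Huynh and Macchia~\cite{AFFHM17} transferred this bound to stable set polytopes of bipartite graphs. They also proved a lower bound of $\Omega(n\log n)$ for incidence graphs of projective planes, and showed that a better bound requires different methods or different graphs. To our knowledge, theirs is the best published lower bound.

These results leave a gap of almost a factor of $n$, which Hu and Laurent~\cite{HL19} also record as open. Hrube\v{s} and Talebanfard~\cite{HT21} single out the question of whether all edge polytopes have extension complexity $O(n^c)$ for some $c<2$. They show that a positive answer, even only for bipartite graphs, would improve the trivial bound for \emph{every} $0/1$-polytope by an exponential factor. We show that the answer is negative.

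\begin{theorem}[Informal, see Corollaries~\ref{cor:exact} and~\ref{cor:approx}]\label{thm:informal}
For every $\e>0$ and all large $n$, there is an $n$-vertex bipartite graph for which each of the following tasks requires $n^{2-\e}$ inequalities, however many auxiliary variables are used:
\begin{enumerate}[label=(\alph*)]
\item describing its stable set polytope,
\item describing its edge polytope,
\item describing the order polytope of the poset of height two that it defines,
\item approximating its stable set polytope within a factor $1+\gamma$, for a constant $\gamma=\gamma(\e)>0$.
\end{enumerate}
\end{theorem}

It helps to view the problem as a communication task. Alice holds an edge and Bob holds a stable set. These two sets share at most one vertex, and the slack of Alice's inequality at Bob's point is $1$ exactly when they are disjoint. The slack matrix is thus a restriction of unique disjointness, the problem studied by Razborov~\cite{Razborov92} that also underlies~\cite{FMPTW15}. Alice can afford to name one of her endpoints, since there are only $n$ choices. We have to show that she must nearly name both.

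Our proof has two parts. The first constructs a problem of constant size in which full knowledge of one endpoint, together with a bounded amount of knowledge of the other, does not suffice. The second lifts this problem to a large random graph. The second part follows the approach that relates linear programs to nonnegative combinations of juntas~\cite{CLRS16,GLMWZ16,KMR17}, and it uses the density-restoring partition of~\cite{GPW20}. Those works obtain a polynomial bound with an unspecified constant in the exponent from a product set of rows. Here the rows are the edges of a graph, and we need a bound that is almost equal to their number. We obtain it by showing that the exceptional rows of any rectangle have a small vertex cover.

Theorem~\ref{thm:informal} determines the exponent, but not the lower-order factors. The term $o(1)$ that our proof yields in the exponent tends to zero very slowly, and we make no attempt to optimize it.

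\begin{open}\label{open:log}
Are there $n$-vertex bipartite graphs whose stable set polytopes have extension complexity $n^2/(\log n)^{O(1)}$?
\end{open}

\section{Model and Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\ldots,n\}$. A set \dft{blocks} a family of sets if it meets every member of the family. Two families are \dft{cross-intersecting} if every member of one meets every member of the other. For a real function $f$ and a subset $A$ of its domain, $f(A)$ is the sum of $f$ over $A$.

\subsection{Polytopes of Bipartite Graphs}

\begin{definition}[Extension Complexity]
The \dft{extension complexity} $\xc(\poly)$ of a polytope $\poly$ is the least number of facets of a polytope that has $\poly$ as an affine image.
\end{definition}

\begin{definition}[The Three Polytopes]
Let $G$ be a bipartite graph with sides $U,V$ and edge set $E$.
\begin{enumerate}
\item $\STAB(G)$ is the convex hull of the characteristic vectors of the stable sets of $G$.
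\item $\EDGE(G)$ is the convex hull of the characteristic vectors of the edges of $G$.
\item The \dft{order polytope}~\cite{Stanley86} of $G$ consists of all $x\in[0,1]^{U\cup V}$ such that $x_u\le x_v$ for every $uv\in E$ with $u\in U$ and $v\in V$.
\end{enumerate}
\end{definition}

By total unimodularity, $\STAB(G)$ consists of all $x\in[0,1]^{U\cup V}$ with $x_u+x_v\le1$ for every edge $uv$. Replacing $x_v$ by $1-x_v$ for all $v\in V$ therefore maps it onto the order polytope.

\begin{definition}[Edge versus Stable Set Matrix]
The matrix $M_G$ has a row for every edge $e$ and a column for every stable set $C$ of $G$, and $M_G(e,C)=1-|e\cap C|\in\{0,1\}$. We write $M_G+\gamma$ for the matrix obtained by adding $\gamma$ to every entry.
\end{definition}

\subsection{Known Results}

The \dft{nonnegative rank} $\rkp(M)$ of a nonnegative matrix is the least number of nonnegative rank-one matrices that sum to $M$. Deleting or repeating rows and columns does not increase it. A \dft{rectangle} is the product of a set of rows and a set of columns, either of which may be empty.

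\begin{theorem}[Yannakakis~\cite{Yannakakis91}; see also~\cite{FKPT13}]\label{thm:yannakakis}
Let $\poly$ be a polytope of dimension at least $1$. Let $z_1,z_2,\ldots$ be finitely many points of $\poly$, and let $\ell_1,\ell_2,\ldots$ be finitely many affine functions that are nonnegative on $\poly$. Then the matrix $(\ell_i(z_j))$ has nonnegative rank at most $\xc(\poly)$.
\end{theorem}

\begin{theorem}[Hyperplane Separation Bound, due to Fiorini; see~\cite{Rothvoss17}]\label{thm:hsb}
Let $M$ be a matrix with entries in $[0,b]$, and let $W$ be a real matrix of the same shape. If $W(F\times Q)\le\alpha$ for every rectangle $F\times Q$, then $\langle W,M\rangle\le b\,\alpha\cdot\rkp(M)$.
\end{theorem}

We also use the inequalities of Chernoff, Bernstein and McDiarmid in their standard forms~\cite{BLM13}.

\section{Main Results}\label{sec:results}

All of our lower bounds follow from one statement about the matrix $M_G$.

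\begin{theorem}[Nonnegative Rank of the Edge versus Stable Set Matrix]\label{thm:main}
For every $\e>0$ there is $\gamma>0$ such that the following holds for all sufficiently large $n$. There is a bipartite graph $G$ with $n$ vertices on each side such that
\[
\rkp(M_G+\gamma')\ge n^{2-\e}\qquad\text{for all }0\le\gamma'\le\gamma.
\]
\end{theorem}

Taking $\gamma'=0$ gives the bound for exact formulations.

\begin{corollary}[Extension Complexity of the Three Polytopes]\label{cor:exact}
The maximum of $\xc(\STAB(G))$ over all $n$-vertex bipartite graphs $G$ is $n^{2-o(1)}$. The same holds for $\EDGE(G)$ and for the order polytope of $G$.
\end{corollary}

One may wonder whether this hardness comes only from insisting on an exact description. As in~\cite{BFPS15}, the shifted matrices show that it does not.

\begin{corollary}[Extension Complexity of Relaxations]\label{cor:approx}
For every $\e>0$ there is $\gamma>0$ such that for all sufficiently large $n$, some $n$-vertex bipartite graph $G$ has the following property. Every polytope $\poly$ with $\STAB(G)\subseteq\poly\subseteq(1+\gamma)\STAB(G)$ satisfies $\xc(\poly)\ge n^{2-\e}$.
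\end{corollary}

Section~\ref{sec:warmup} describes the embedding and isolates the finite object that the proof needs. Section~\ref{sec:proof} constructs this object, lifts it to a graph, and derives the three results above.

\section{Warm Up: Embedding a Small Problem into a Graph}\label{sec:warmup}

Let $\Gamma$ be a finite set, and let $\cA$ and $\cB$ be cross-intersecting families of subsets of $\Gamma$.

\begin{definition}[Patterns]
A \dft{pattern} is a pair $\pi=(X,Y)$ of disjoint subsets of $\Gamma$. Its \dft{weight} is $|\pi|=|X|+|Y|$. It is \dft{tight} if $X$ contains a member of $\cA$ or $Y$ contains a member of $\cB$. Otherwise it is \dft{loose}.
\end{definition}

Since $X$ and $Y$ are disjoint, the two reasons for being tight never hold together. This lets us turn patterns into entries of $M_G$.

Let $N$ be a positive integer, and give every vertex $w\in U\cup V$ a set $\Phi_w\subseteq\Gamma\times[N]$. The \dft{disjointness graph} $G$ joins $u\in U$ to $v\in V$ when $\Phi_u\cap\Phi_v=\varnothing$. A \dft{pointer} is a vector $p\in[N]^\Gamma$. The \dft{trace} of a vertex $w$ under $p$ is
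\[
p(w)=\{i\in\Gamma:(i,p_i)\in\Phi_w\}.
\]

\begin{lemma}[Patterns $\hookrightarrow$ Stable Sets]\label{lem:embed}
For every pointer $p$ there is a stable set $C_p$ of $G$ with the following property. For every edge $uv$, the pair $(p(u),p(v))$ is a pattern, and $M_G(uv,C_p)=1$ if and only if this pattern is loose.
\end{lemma}

\begin{proof}
Let $C_p$ consist of the vertices of $U$ whose trace contains a member of $\cA$, and the vertices of $V$ whose trace contains a member of $\cB$. The endpoints of an edge have disjoint traces, so at most one of them lies in $C_p$. Neither does exactly when the pattern is loose.
\end{proof}

We will take $N$ to be a small power of $n$. A factorization of subquadratic size can then devote a separate term to each choice of one endpoint and of a few coordinates of $p$. Such a term can determine the whole trace of one endpoint and a small part of the trace of the other. This suggests the next two definitions.

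\begin{definition}[Cells]
A \dft{$d$-cell} is a set of patterns of one of the two forms
\[
\{(X,Y):X\cap D=S,\ Y=Y_0\}\qquad\text{or}\qquad\{(X,Y):X=X_0,\ Y\cap D=S\},
\]
where $S\subseteq D\subseteq\Gamma$, $|D|\le d$, and $X_0,Y_0\subseteq\Gamma$.
\end{definition}

\begin{definition}[Witness]\label{def:witness}
Let $k,d$ be positive integers. A \dft{$(k,d)$-witness} consists of $\Gamma,\cA,\cB$ as above, and two nonnegative functions $\Lambda^+,\Lambda^-$ on patterns that vanish on all patterns of weight greater than $k$, such that:
\begin{enumerate}[label=(W\arabic*)]
\item $\Lambda^+$ is a probability distribution supported on loose patterns;
\item the total mass of $\Lambda^-$ on loose patterns is at most $1/2$;
\item $\Lambda^-(\cT)\ge2\Lambda^+(\cT)$ for every $d$-cell $\cT$.
\end{enumerate}
\end{definition}

A witness proves that the indicator of the loose patterns is not a nonnegative combination of indicators of $d$-cells. Indeed, $\Lambda^+-\Lambda^-$ has a positive sum over the loose patterns and a nonpositive sum over each cell. The parameter $k$ measures how rare the relevant patterns are in the graph, and so it governs the loss in the lifting. We need $d$ to be much larger than $k$.

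\begin{proposition}[Witnesses Exist]\label{prop:witness}
For every integer $R\ge2$ there is a $(k,d)$-witness with $d/k=(R-1)/203$.
\end{proposition}

\begin{proposition}[Witnesses Lift]\label{prop:lift}
For every $(k,d)$-witness there is $\gamma>0$ such that the following holds for all sufficiently large $n$. There is a bipartite graph $G$ with $n$ vertices on each side such that $\rkp(M_G+\gamma')\ge n^{2-500k/d}$ for all $0\le\gamma'\le\gamma$.
\end{proposition}

\section{General Proof of Main Results}\label{sec:proof}

\subsection{Constructing a Witness}

Informally, a cell that contains no tight pattern has to certify that one of the sets $X,Y$ contains no member of its family. We will force every short certificate to check that this set avoids a special set, called a key. We then give two distributions, $\mu$ and $\nu$, such that any short check that includes a key succeeds far more often under $\nu$ than under $\mu$. Cells that cover the mass of $\mu$ thus cover the mass of $\nu$ too many times. Penalizing a second distribution of positive entries in this way is the idea of the smooth rectangle bound~\cite{JK10} and of the ``jokers'' of Chakrabarti and Regev~\cite{CR12}.

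\subsubsection{Keys and Blockers}

For disjoint sets $S$ and $Z$, let $\cC(S,Z)$ be the event that a random set $X$ contains $S$ and is disjoint from $Z$.

\begin{lemma}[Keys]\label{lem:keys}
For every $K\ge1$ there are a finite set $\Omega$, a positive integer $\tau$, a family of nonempty subsets of $\Omega$ called \dft{keys}, and probability distributions $\mu,\nu$ on subsets of $\Omega$, with the following properties. Call a subset of $\Omega$ a \dft{blocker} if it meets every key.
\begin{enumerate}[label=(\alph*)]
\item Every key, and every set in the support of $\mu$ or $\nu$, has at most $\tau/K$ elements.
\item Every blocker has more than $\tau$ elements.
\item If $Z\subseteq\Omega$ has at most $K\tau$ elements and contains no key, then some blocker with at most $200\tau$ elements is disjoint from $Z$.
\item If $Z\subseteq\Omega$ has at most $K\tau$ elements and contains a key, then $\nu(\cC(S,Z))\ge K\mu(\cC(S,Z))$ for every $S\subseteq\Omega\setminus Z$.
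\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be an integer that is sufficiently large in terms of $K$. All asymptotic notation in this proof refers to $h\to\infty$. Set
\[
g=h^7,\qquad q=hg=h^8,\qquad \Omega=[qg],\qquad \tau=\lfloor\tfrac14q\ln h\rfloor,\qquad\lambda=\sqrt{\ln h},\qquad\theta=\lambda/g.
\]

\paragraph{The lines.}
Choose functions $f_1,\ldots,f_h\colon\Omega\to[q]$ independently and uniformly at random. The \emph{lines} are the $hq=h^9$ sets $f_a^{-1}(b)$ with $a\in[h]$ and $b\in[q]$. Every point lies on exactly $h$ lines. With probability $1-o(1)$, all of the following hold:
\begin{enumerate}[label=(L\arabic*)]
\item every line has between $g/2$ and $2g$ points;
\item any two lines share at most $h$ points;
\item every set of $\tau$ points is disjoint from at least $h$ lines.
\end{enumerate}
Property (L1) follows from Chernoff's inequality. For (L2), two lines of the same function are disjoint. Two lines of different functions share $h$ or more points with probability at most $(qg)^hq^{-2h}=h^{-h}$, and there are at most $h^{18}$ pairs.

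For (L3), fix a set of $\tau$ points. The number of lines that it misses has mean $hq(1-1/q)^\tau\ge qh^{2/3}$. This number is a function of $h\tau$ independent values $f_a(i)$, and changing one value changes it by at most $1$. By McDiarmid's inequality, it is less than half of its mean with probability at most
\[
\exp\bigl(-q^2h^{4/3}/(2h\tau)\bigr)\le\exp\bigl(-2qh^{1/3}/\ln h\bigr).
\]
There are at most $h^{15\tau}\le\exp(4q\ln^2h)$ sets of $\tau$ points, so a union bound gives (L3).

Fix functions that satisfy (L1)--(L3). A point that lies on $j\ge1$ of some given lines lies on $\binom j2\ge j-1$ pairs of them. Hence (L2) implies that for any $r$ distinct lines $\ell_1,\ldots,\ell_r$ and any set $Z$,
\begin{equation}\label{eq:incidence}
\sum_{j=1}^r|\ell_j\cap Z|\le\bigl|Z\cap(\ell_1\cup\cdots\cup\ell_r)\bigr|+r^2h.
\end{equation}

A key is a union of $h$ distinct lines. It has at most $2gh=2q\le\tau/K$ points. Part~(b) follows from (L3).

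\paragraph{Proof of (c).}
Call a line \emph{crowded} if fewer than $g/4$ of its points lie outside $Z$. A crowded line has more than $g/4$ points in $Z$. If there were $h^2$ crowded lines, then \eqref{eq:incidence} would give $h^9/4\le K\tau+h^5$, which is false. So there are fewer than $h^2$. From each crowded line that is not contained in $Z$, choose one point outside $Z$.

Next, sample $\lceil40q\ln h\rceil$ independent uniform points of $\Omega$. For a line $\ell$ that is not crowded, each sample lies in $\ell\setminus Z$ with probability at least $1/(4q)$. All samples miss $\ell\setminus Z$ with probability at most $h^{-10}$. As there are $h^9$ lines, some outcome meets all of these sets. Keep the points of this outcome that lie outside $Z$.

We have chosen at most $h^2+40q\ln h+1\le200\tau$ points outside $Z$, and they meet every line that is not contained in $Z$. Every key includes such a line, because $Z$ contains no key. So the chosen points form a blocker.

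\paragraph{Three auxiliary distributions.}
Under $\mu_0$, each point belongs to $X$ independently with probability $\theta$. Under $\nu_1$, the same holds with probability $2\theta$. To sample from $\nu_2$, first \emph{erase} each line independently with probability $1/h$. A point is \emph{alive} if none of its lines is erased, which happens with probability $\sigma=(1-1/h)^h\ge1/4$. Then put each alive point into $X$ independently with probability $\theta/\sigma\le4\theta$.

Let $S,Z$ be as in (d), and write $\cC=\cC(S,Z)$, $s=|S|$ and $z=|Z|$. We claim that
\begin{equation}\label{eq:ratio}
\nu_1(\cC)+\nu_2(\cC)\ge8K\mu_0(\cC).
\end{equation}
Note that
\[
\mu_0(\cC)\le\theta^se^{-\theta z}\qquad\text{and}\qquad\theta z\le\tfrac14\lambda Kh\ln h.
\]

Suppose first that $s\ge h^2$. Then $\nu_1(\cC)\ge(2\theta)^se^{-4\theta z}\ge2^{h^2}e^{-3\theta z}\mu_0(\cC)$. Since $\theta z=o(h^2)$, this proves \eqref{eq:ratio}.

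Now suppose that $s<h^2$. Let $\cS$ be the set of lines that meet $S$, so that $|\cS|\le sh$. Let $\cK$ be a set of $h$ lines contained in $Z$. The sets $\cS$ and $\cK$ are disjoint, and $|\cS\cup\cK|\le h^3$. Put $r=\lceil\ln^2h\rceil$. Let $H$ be the event that no line of $\cS$ is erased and exactly $r$ lines of $\cK$ are erased. Then
\[
\Pr[H]\ge\sigma^s\binom hr h^{-r}(1-1/h)^{h-r}\ge\tfrac14\sigma^sr^{-r}.
\]
On $H$, all points of $S$ are alive. If $A$ denotes the number of alive points of $Z$, it follows that
\begin{equation}\label{eq:nu2}
\nu_2(\cC)\ge\tfrac14\theta^sr^{-r}\,\Ex\bigl[(1-\theta/\sigma)^A\mid H\bigr].
\end{equation}

To bound $\Ex[A\mid H]$, condition also on which $r$ lines of $\cK$ are erased. By (L1) and \eqref{eq:incidence}, these lines cover at least $rg/2-r^2h\ge rg/3$ points of $Z$, and none of those points is alive. Any other point $i\in Z$ that lies on $e_i$ lines of $\cS\cup\cK$ is alive with probability
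\[
(1-1/h)^{h-e_i}\le\sigma\cdot4^{e_i/h}\le\sigma(1+3e_i/h).
\]
The last step uses convexity and $0\le e_i\le h$. By \eqref{eq:incidence}, $\sum_{i\in Z}e_i\le z+h^7=z+g$. Therefore
\[
\Ex[A\mid H]\le\sigma\bigl(z-rg/3+3(z+g)/h\bigr).
\]
We now use Jensen's inequality, the bound $1-x\ge e^{-x-x^2}$ for $0\le x\le1/2$, and $A\le z$. They give
\begin{align*}
\Ex\bigl[(1-\theta/\sigma)^A\mid H\bigr]
&\ge\exp\bigl(-\theta z+\lambda r/3-3\theta z/h-3\lambda/h-16\theta^2z\bigr)\\
&\ge\exp\bigl(-\theta z+\lambda r/3-\lambda K\ln h-1\bigr).
\end{align*}
Together with \eqref{eq:nu2}, this yields
\[
\nu_2(\cC)\ge\tfrac14\exp\bigl(\lambda r/3-r\ln r-\lambda K\ln h-1\bigr)\,\mu_0(\cC).
\]
The exponent tends to infinity, because $\ln r=o(\lambda)$ and $\ln h=o(r)$. This completes the proof of \eqref{eq:ratio}.

\paragraph{Proof of (a) and (d).}
Let $\mu$ be $\mu_0$ conditioned on $|X|\le2\lambda q$. Let $\nu$ be $(\nu_1+\nu_2)/2$ conditioned on $|X|\le10\lambda q$. Since $10\lambda q\le\tau/K$, part~(a) holds.

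The mean of $|X|$ under $\mu_0$ is $\lambda q$, so Markov's inequality gives $\mu(\cC)\le2\mu_0(\cC)$. If $s>2\lambda q$, then $\mu(\cC)=0$ and there is nothing to prove. Otherwise, consider $\nu_1$ conditioned on $\cC$, or $\nu_2$ conditioned on $\cC$ and on the set of erased lines. In either case, each point outside $S$ belongs to $X$ with probability at most $4\theta$. Thus $|X\setminus S|\le8\lambda q$, and hence $|X|\le10\lambda q$, with conditional probability at least $1/2$. By \eqref{eq:ratio},
\[
\nu(\cC)\ge\tfrac14\bigl(\nu_1(\cC)+\nu_2(\cC)\bigr)\ge2K\mu_0(\cC)\ge K\mu(\cC).\qedhere
\]
\end{proof}

\subsubsection{The Cross-Intersecting Families}

We now combine copies of $\Omega$ so that a small set can block $\cA$ or $\cB$ only by containing a key on the appropriate side. This is related to a problem of Balodis, Ben-David, G\"o\"os, Jain and Kothari~\cite{BBGJK21}, who construct intersecting hypergraphs with a two-coloring in which all monochromatic hitting sets are large. Since keys are much smaller than blockers, the classical random tournament argument of Erd\H{o}s~\cite{Erdos63} is enough for our purpose.

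Fix $R\ge2$. Choose $L\ge R$ with $2L^R(1-2^{-R})^L<1$, and let $I,J$ be disjoint sets of size $L$. Orient each pair in $I\times J$ independently at random, and write $x\to y$ for an arc. By a union bound, some orientation has the following property:
\begin{quote}
($\ast$)\quad For every set of at most $R$ vertices on one side, some vertex on the other side has an arc to each of them.
\end{quote}

Fix such an orientation, and apply Lemma~\ref{lem:keys} with $K=8L$. Let $\Gamma$ be the disjoint union of copies $\Omega_x$ of $\Omega$, one for each $x\in I\cup J$. A subset of $\Gamma$ has \dft{type $x$} if it is the union of
\begin{itemize}
\item a blocker in $\Omega_x$ with at most $200\tau$ elements, and
\item one key in $\Omega_y$ for every $y$ with $y\to x$.
\end{itemize}
Let $\cA$ consist of all sets whose type is in $I$, and $\cB$ of all sets whose type is in $J$. By parts (a) and (b) of Lemma~\ref{lem:keys}, each of these sets has more than $\tau$ and at most $201\tau$ elements.

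The families $\cA$ and $\cB$ are cross-intersecting. Indeed, any $x\in I$ and $y\in J$ are joined by an arc, say $x\to y$. A set of type $x$ then contains a blocker in $\Omega_x$, and a set of type $y$ contains a key in $\Omega_x$.

\begin{lemma}[Small Blocking Sets Contain Keys]\label{lem:blocking}
Let $Z\subseteq\Gamma$ with $|Z|\le R\tau$. If $Z$ blocks $\cA$, then $Z$ contains a key in $\Omega_x$ for some $x\in I$. If $Z$ blocks $\cB$, the same holds for some $x\in J$.
\end{lemma}

\begin{proof}
By symmetry, we may assume that $Z$ blocks $\cA$. Let $J'$ be the set of $y\in J$ for which $Z\cap\Omega_y$ is a blocker. By Lemma~\ref{lem:keys}(b), $|J'|\le R$. By ($\ast$), some $x\in I$ has an arc to every vertex of $J'$. Every $y$ with $y\to x$ is then outside $J'$, so $\Omega_y$ has a key that is disjoint from $Z$.

Suppose that $Z\cap\Omega_x$ contains no key. As $R\le K$, Lemma~\ref{lem:keys}(c) gives a blocker in $\Omega_x\setminus Z$ with at most $200\tau$ elements. Together with the keys just found, it forms a set of type $x$ that is disjoint from $Z$. This is a contradiction.
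\end{proof}

\subsubsection{The Two Weight Functions}

\begin{proof}[Proof of Proposition~\ref{prop:witness}]
Let $k=203\tau$ and $d=(R-1)\tau$. Let $\mu_I$ be the distribution of the union of independent samples from $\mu$, one in each $\Omega_x$ with $x\in I$. Let $\nu_I$ be defined in the same way, except that in one uniformly chosen copy we sample from $\nu$. Define $\mu_J$ and $\nu_J$ analogously. Every set in the support of these four distributions has at most $L\tau/K\le\tau$ elements, and so it contains no member of $\cA$ or $\cB$. Put
\begin{align*}
\Lambda^+(X,Y)&=\mu_I(X)\mu_J(Y),\\
\Lambda^-(X,Y)&=\tfrac14\nu_I(X)\mu_J(Y)+\tfrac14\mu_I(X)\nu_J(Y)+2\cdot\mathbf 1\bigl[(X,Y)\text{ is tight and has weight at most }k\bigr].
\end{align*}
Both functions vanish on patterns of weight greater than $k$, and (W1) and (W2) hold.

For (W3), it suffices by symmetry to consider a $d$-cell $\cT=\{(X,Y):X\cap D=S,\ Y=Y_0\}$. We may assume that $\Lambda^+(\cT)>0$. Then $S$ lies in the copies indexed by $I$, the set $Y_0$ lies in the copies indexed by $J$, and $|S|,|Y_0|\le\tau$. Let $Z=(D\setminus S)\cup Y_0$. This set is disjoint from $S$ and has at most $R\tau$ elements. The cell $\cT$ consists of the pairs $(X,Y_0)$ with $X\in\cC(S,Z)$.

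If some $A\in\cA$ is disjoint from $Z$, then $(S\cup A,Y_0)$ is a tight pattern in $\cT$ of weight at most $203\tau$. In this case $\Lambda^-(\cT)\ge2\ge2\Lambda^+(\cT)$.

Otherwise $Z$ blocks $\cA$. By Lemma~\ref{lem:blocking}, it contains a key in $\Omega_x$ for some $x\in I$. We have
\[
\mu_I(\cC(S,Z))=\prod_{x'\in I}\mu\bigl(\cC(S\cap\Omega_{x'},Z\cap\Omega_{x'})\bigr).
\]
By Lemma~\ref{lem:keys}(d), replacing $\mu$ by $\nu$ in the factor of $x$ multiplies this product by at least $K$. The distribution $\nu_I$ makes this replacement with probability $1/L$. Hence $\nu_I(\cC(S,Z))\ge8\mu_I(\cC(S,Z))$, and
\[
\Lambda^-(\cT)\ge\tfrac14\nu_I(\cC(S,Z))\,\mu_J(Y_0)\ge2\Lambda^+(\cT).\qedhere
\]
\end{proof}

\subsection{Lifting a Witness to a Graph}

Fix a $(k,d)$-witness and let $m=|\Gamma|$. Throughout this subsection, $n$ is sufficiently large in terms of the witness, and
\[
N=\lceil n^{64/d}\rceil,\qquad\delta=N^{-1/2},\qquad t=N^{k+2}.
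\]
In particular, $n^2\le N^{d/32}$ and $\ln n=O(\ln N)$.

\subsubsection{Structured Sets of Pointers}

\begin{definition}[Spread and Structured]
Let $T\subseteq\Gamma$. A nonnegative function $\rho$ on $[N]^T$ is \dft{spread} if for every $T'\subseteq T$ and every $b\in[N]^{T'}$, the mass of the vectors that agree with $b$ on $T'$ is at most $N^{-3|T'|/4}$. (For $T'=\varnothing$, this says that the total mass $\|\rho\|_1$ is at most $1$.) A nonempty set $P$ of pointers is \dft{$D$-structured} if its members agree on $D\subseteq\Gamma$, and the marginal on $\Gamma\setminus D$ of the uniform distribution on $P$ is spread.
\end{definition}

Every marginal of a spread function is spread. The next lemma is the density-restoring partition of~\cite{GPW20}; see also~\cite{GLMWZ16,KMR17}. We include its short proof.

\begin{lemma}[Partition]\label{lem:partition}
Let $s>0$. Every set of pointers can be partitioned into a remainder of size at most $N^{m-s/4}$, and parts each of which has size at least $N^{m-s}$ and is $D$-structured for some $D$ with $|D|\le s$.
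\end{lemma}

\begin{proof}
Repeat the following while the remaining set $Q$ has more than $N^{m-s/4}$ members. Choose an inclusion-maximal $D$ such that at least an $N^{-3|D|/4}$ fraction of $Q$ agrees with a single $b\in[N]^D$. (The empty set qualifies.) Remove the set $P$ of these members from $Q$. By maximality, $P$ is $D$-structured. Moreover, $N^{m-|D|}\ge|P|>N^{m-s/4-3|D|/4}$. This gives $|D|<s$, and then $|P|>N^{m-s}$.
\end{proof}

\subsubsection{The Random Graph}

Let $|U|=|V|=n$. For every $w\in U\cup V$, let $\Phi_w$ contain each element of $\Gamma\times[N]$ independently with probability $\delta$. Let $G$ be the disjointness graph of these sets. At this density two sets are disjoint with constant probability. Disjointness graphs of sets of such density also serve as examples without large complete bipartite subgraphs in~\cite{HMST24}.

\begin{definition}[Tests]
An \dft{edge test} consists of a pattern $(X,Y)$ of weight at most $k+1$ and a spread probability distribution $\rho$ on $[N]^{X\cup Y}$. An edge $uv$ \dft{passes} it if
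\[
\Pr_{p\sim\rho}\bigl[X\subseteq p(u)\text{ and }Y\subseteq p(v)\bigr]\in[0.9,1.1]\cdot\delta^{|X|+|Y|}.
\]
A \dft{vertex test} consists of a set $Y\subseteq\Gamma$ of size at most $k+1$ and a spread probability distribution $\rho$ on $[N]^Y$. A vertex $w$ \dft{passes} it if $\Pr_{p\sim\rho}[Y\subseteq p(w)]\in[0.9,1.1]\cdot\delta^{|Y|}$.
\end{definition}

These events depend only on the coordinates of $p$ on which $\rho$ is defined. A fixed test is passed with very high probability, by the following estimate. Its proof is in Appendix~\ref{app:concentration}.

\begin{lemma}[Concentration]\label{lem:concentration}
Let $|T|\le k+1$, let $\rho$ be a spread function on $[N]^T$, and let $\beta\in[\delta/2,\delta]$. Let $\xi_{i,a}$, for $i\in T$ and $a\in[N]$, be independent Bernoulli variables with mean $\beta$. With probability at least $1-\exp(-N^{1/5})$,
\[
\Bigl|\beta^{-|T|}\sum_{p}\rho(p)\prod_{i\in T}\xi_{i,p_i}-\|\rho\|_1\Bigr|\le\frac1{30}.
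\]
\end{lemma}

We need a statement about all tests at once. The key point is that each test involves at most $k+1$ coordinates, so the number of exceptions depends on $k$ and not on $d$ or $m$.

\begin{lemma}[Few Exceptions]\label{lem:graph}
There is a choice of the sets $\Phi_w$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|E|\ge4^{-m}n^2/2$;
\item every edge passes every edge test in which $\rho$ is uniform;
\item for every edge test, the edges that fail it contain no matching of size $t$;
\item for every vertex test, fewer than $t$ vertices fail it.
\end{enumerate}
\end{lemma}

\begin{proof}
A given pair is an edge with probability $(1-1/N)^{mN}\ge4^{-m}$. Since $|E|\le n^2$, part~(a) holds with probability at least $4^{-m}/2$. It suffices to show that each of the other parts holds with probability $1-o(1)$.

Fix a pattern $(X,Y)$ of weight at most $k+1$ and a spread function $\rho$ on $[N]^{X\cup Y}$. Call a pair $(u,v)\in U\times V$ \emph{bad} for $(X,Y,\rho)$ if it is an edge and
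\[
\Bigl|\delta^{-|X|-|Y|}\rho\bigl(\{p:X\subseteq p(u),\ Y\subseteq p(v)\}\bigr)-\|\rho\|_1\Bigr|>\frac1{20}.
\]
Condition on $uv$ being an edge. The elements of $\Gamma\times[N]$ still behave independently. Each lies in $\Phi_u$ with probability $\beta=\delta/(1+\delta)$, and in $\Phi_v$ with the same probability. As $X$ and $Y$ are disjoint, the indicators of $(i,a)\in\Phi_u$ for $i\in X$ and of $(i,a)\in\Phi_v$ for $i\in Y$ are mutually independent. Also $(\beta/\delta)^{k+1}=1-o(1)$. By Lemma~\ref{lem:concentration}, the pair is therefore bad with probability at most $\exp(-N^{1/5})$. The uniform distribution is spread, so a union bound over $n^2$ pairs and at most $3^m$ patterns gives~(b).

For (c), consider all triples $(X,Y,\rho')$ as above in which the values of $\rho'$ are multiples of $N^{-2k-2}$. There are at most $3^m(N^{2k+2}+1)^{N^{k+1}}\le e^t$ of them. Vertex-disjoint pairs are bad independently. The probability that some such triple has $t$ vertex-disjoint bad pairs is thus at most
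\[
e^t\,n^{2t}\exp(-tN^{1/5})=o(1).
\]
Now take any edge test $(X,Y,\rho)$, and round every value of $\rho$ down to a multiple of $N^{-2k-2}$. The result $\rho'$ is spread, and $\|\rho-\rho'\|_1\le N^{-k-1}=o(\delta^{k+1})$. Hence every edge that fails the test is bad for $(X,Y,\rho')$. This proves~(c).

Part~(d) follows by the same argument, with single vertices in place of pairs and with $\beta=\delta$.
\end{proof}

Fix sets $\Phi_w$ as in Lemma~\ref{lem:graph}. Let $P$ be a $D$-structured set of pointers. An edge or a vertex is \dft{regular for $P$} if it passes every test whose sets are disjoint from $D$ and whose distribution is the corresponding marginal of the uniform distribution on $P$. At most $3^m$ edge tests and at most $2^m$ vertex tests are involved. The endpoints of a maximal matching form a vertex cover. Hence:
\begin{enumerate}[label=(R\arabic*)]
\item the edges that are not regular for $P$ have a vertex cover of size at most $2\cdot3^mt$;
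\item at most $2^mt$ vertices are not regular for $P$.
\end{enumerate}

Regularity also controls the exact traces. Let $uv$ be a regular edge, and let $(X,Y)$ be a pattern of weight at most $k$ with $X\cup Y$ disjoint from $D$. Then
\begin{equation}\label{eq:edge-trace}
\Pr_{p\in P}\bigl[p(u)\setminus D=X\text{ and }p(v)\setminus D=Y\bigr]\in[0.8,1.2]\cdot\delta^{|X|+|Y|}.
\end{equation}
The upper bound comes from the test for $(X,Y)$. For the lower bound, subtract the probabilities that one of the traces contains a further element outside $D$. The traces are disjoint, so such an element lies outside $X\cup Y$. There are at most $2m$ such events, and each has probability at most $1.1\,\delta^{|X|+|Y|+1}$. In the same way, if $w$ is a regular vertex and $Y\subseteq\Gamma\setminus D$ has at most $k$ elements, then
\begin{equation}\label{eq:vertex-trace}
\Pr_{p\in P}\bigl[p(w)\setminus D=Y\bigr]\in[0.8,1.2]\cdot\delta^{|Y|}.
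\end{equation}

\subsubsection{The Weight of a Rectangle}

Define a matrix $W$, with rows indexed by edges and columns indexed by pointers, by
\[
W(uv,p)=N^{-m}\,\delta^{-|\pi|}\bigl(\Lambda^+(\pi)-\Lambda^-(\pi)\bigr),\qquad\text{where }\pi=(p(u),p(v)).
\]
The factor $\delta^{-|\pi|}$ compensates for the rarity of the pattern. Every entry of $W$ is at most $\kappa=N^{k/2-m}$. We bound the weight of a rectangle in three steps.

\begin{lemma}[Regular Edges]\label{lem:regular}
If $P$ is $D$-structured with $|D|\le d$, and $uv$ is regular for $P$, then $W(\{uv\}\times P)\le0$.
\end{lemma}

\begin{proof}
The sets $S=p(u)\cap D$ and $S'=p(v)\cap D$ are the same for all $p\in P$. Let $\cT$ be the set of patterns $(X,Y)$ with $X\cap D=S$ and $Y\cap D=S'$. Splitting $\cT$ by the value of $Y$ partitions it into $d$-cells, so (W3) gives $\Lambda^-(\cT)\ge2\Lambda^+(\cT)$. By \eqref{eq:edge-trace}, each $\pi\in\cT$ of weight at most $k$ arises from a fraction of $P$ that lies in $[0.8,1.2]\cdot\delta^{|\pi|-|S|-|S'|}$. Therefore
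\[
W(\{uv\}\times P)\le|P|\,N^{-m}\delta^{-|S|-|S'|}\bigl(1.2\,\Lambda^+(\cT)-0.8\,\Lambda^-(\cT)\bigr)\le0.\qedhere
\]
\end{proof}

\begin{lemma}[Stars]\label{lem:star}
Let $F$ be a set of edges with a common endpoint, and let $P$ be any set of at least $N^{m-d/8}$ pointers. Then $W(F\times P)\le2^m(t+1)\kappa|P|$.
\end{lemma}

\begin{proof}
By symmetry, assume that the common endpoint is $u\in U$. Split $P$ into at most $2^m$ classes according to the trace $p(u)$, and apply Lemma~\ref{lem:partition} with $s=d$ to each class. The remainders contain at most $2^mN^{m-d/4}\le2^m|P|/n$ pointers in total. Since $|F|\le n$, they contribute at most $2^m\kappa|P|$.

Consider a $D$-structured part $P'$ in the class where $p(u)=X_0$. Let $uv\in F$, where the vertex $v$ is regular for $P'$. The set $S=p(v)\cap D$ is the same for all $p\in P'$. So all patterns $(p(u),p(v))$ with $p\in P'$ lie in the $d$-cell $\cT=\{(X,Y):X=X_0,\ Y\cap D=S\}$. By \eqref{eq:vertex-trace}, each $(X_0,Y)\in\cT$ of weight at most $k$ arises from a fraction of $P'$ that lies in $[0.8,1.2]\cdot\delta^{|Y|-|S|}$. By (W3),
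\[
W(\{uv\}\times P')\le|P'|\,N^{-m}\delta^{-|X_0|-|S|}\bigl(1.2\,\Lambda^+(\cT)-0.8\,\Lambda^-(\cT)\bigr)\le0.
\]
By (R2), at most $2^mt$ edges of $F$ remain, and they contribute at most $2^mt\kappa|P'|$. Summing over the parts proves the lemma.
\end{proof}

\begin{lemma}[Rectangles]\label{lem:rectangle}
Every rectangle $F\times Q$ satisfies $W(F\times Q)\le5\cdot6^mN^{7k}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:partition} to $Q$ with $s=d/8$. The remainder has at most $N^{m-d/32}\le N^m/n^2$ pointers, so it contributes at most $\kappa N^m=N^{k/2}$.

Let $P$ be one of the parts, so that $|P|\ge N^{m-d/8}$. By Lemma~\ref{lem:regular}, the edges of $F$ that are regular for $P$ contribute at most $0$ to $W(F\times P)$. By (R1), the other edges of $F$ can be partitioned into at most $2\cdot3^mt$ stars. Lemma~\ref{lem:star} now gives $W(F\times P)\le4\cdot6^mt^2\kappa|P|$.

The parts contain at most $N^m$ pointers in total. Hence
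\[
W(F\times Q)\le N^{k/2}+4\cdot6^mN^{2k+4+k/2}\le5\cdot6^mN^{7k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $\gamma=1/(1+12\|\Lambda^-\|_1)$, and let $0\le\gamma'\le\gamma$. Define $M(uv,p)=M_G(uv,C_p)+\gamma'$, with $C_p$ as in Lemma~\ref{lem:embed}. The entries of $M$ lie in $[0,2]$. Since $M$ arises from $M_G+\gamma'$ by deleting and repeating columns, $\rkp(M)\le\rkp(M_G+\gamma')$.

The set of all pointers is $\varnothing$-structured, and every edge is regular for it by Lemma~\ref{lem:graph}(b). By \eqref{eq:edge-trace}, (W1) and (W2), each row therefore contributes at least
\[
0.8-1.2\bigl(\tfrac12+\gamma\|\Lambda^-\|_1\bigr)\ge0.1
\]
to $\langle W,M\rangle$. Theorem~\ref{thm:hsb}, Lemma~\ref{lem:graph}(a) and Lemma~\ref{lem:rectangle} give
\[
\rkp(M)\ge\frac{|E|/10}{10\cdot6^mN^{7k}}\ge\frac{n^2}{200\cdot24^mN^{7k}}.
\]
Finally, $N^{7k}\le2^{7k}n^{448k/d}$, and $k,d,m$ do not depend on $n$. So the right-hand side is at least $n^{2-500k/d}$ for all sufficiently large $n$.
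\end{proof}

\subsection{Derivation of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $R$ with $500\cdot203/(R-1)\le\e$. Apply Proposition~\ref{prop:lift} to the witness given by Proposition~\ref{prop:witness}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:exact} and~\ref{cor:approx}]
Fix $0<\e<1$. Apply Theorem~\ref{thm:main} with $\e/2$ in place of $\e$ and with $\lfloor n/2\rfloor$ vertices on each side. If $n$ is odd, add an isolated vertex, which only adds repeated columns to $M_G$. For large $n$ we obtain an $n$-vertex bipartite graph $G$ with $\rkp(M_G+\gamma')\ge n^{2-\e}$ for all $0\le\gamma'\le\gamma$.

Let $\STAB(G)\subseteq\poly\subseteq(1+\gamma')\STAB(G)$. The functions $1+\gamma'-x_u-x_v$, for $uv\in E$, are nonnegative on $\poly$. Their values at the stable sets form the matrix $M_G+\gamma'$. Theorem~\ref{thm:yannakakis} thus gives $\xc(\poly)\ge n^{2-\e}$. With $\gamma'=\gamma$ this is Corollary~\ref{cor:approx}. With $\gamma'=0$ it is the lower bound for $\STAB(G)$, and hence for the order polytope.

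For every stable set $C$, the function $1-\sum_{w\in C}x_w$ is nonnegative on $\EDGE(G)$. The values of these functions at the edges form the transpose of $M_G$. So $\xc(\EDGE(G))\ge n^{2-\e}$ as well.

All three polytopes have $O(n^2)$ facets or $O(n^2)$ vertices, so their extension complexity is $O(n^2)$. As $\e$ was arbitrary, Corollary~\ref{cor:exact} follows.
\end{proof}

\section{Commentary and Open Problems}\label{sec:commentary}

The lower bound of Aprile \emph{et al.}~\cite{AFFHM17} counts the rectangles needed to cover the nonzero entries of $M_G$. Our argument also uses the fact that the terms of a factorization have to add up to the correct values. This is where the distribution $\nu$ enters: it places negative weight on entries that equal $1$, and so it penalizes rectangles that cover those entries too often.

Bipartite graphs are perfect, so their stable set polytopes have semidefinite descriptions that use a single matrix of order $n+1$~\cite{GLS88}. Corollary~\ref{cor:exact} shows that the gap between linear and semidefinite descriptions of these polytopes can be nearly quadratic.

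Rothvo\ss~\cite{Rothvoss13} showed that some $0/1$-polytopes in $\mathbb R^n$ have extension complexity at least $2^{n/2-o(n)}$. Hrube\v{s} and Talebanfard~\cite{HT21} ask whether all of them have extension complexity $O(2^{cn})$ for some $c<1$. Our result does not answer this question. It shows that a positive answer cannot come from a bound for all edge polytopes, which is the route suggested by their reduction.

Our graphs are random. Apart from density, the proof uses only the pseudorandomness properties listed in Lemma~\ref{lem:graph}.

\begin{open}
Give an explicit family of bipartite graphs whose stable set polytopes have extension complexity $n^{2-o(1)}$.
\end{open}

Finally, the constant $\gamma$ in Corollary~\ref{cor:approx} shrinks as $\e$ does. We do not know whether this is necessary.

\begin{open}
Fix $0<\gamma<1$. Is there $c<2$ such that the stable set polytope of every $n$-vertex bipartite graph has a $(1+\gamma)$-approximation with extension complexity $O(n^c)$?
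\end{open}

\begin{thebibliography}{99}

\bibitem{AFFHM17}
M.~Aprile, Y.~Faenza, S.~Fiorini, T.~Huynh, and M.~Macchia.
Extension complexity of stable set polytopes of bipartite graphs.
In \emph{Graph-Theoretic Concepts in Computer Science (WG)}, LNCS 10520, pages 75--87, 2017. arXiv:1702.08741.

\bibitem{BBGJK21}
K.~Balodis, S.~Ben-David, M.~G\"o\"os, S.~Jain, and R.~Kothari.
Unambiguous DNFs and Alon--Saks--Seymour.
In \emph{Proceedings of FOCS}, 2021. arXiv:2102.08348.

\bibitem{BLM13}
S.~Boucheron, G.~Lugosi, and P.~Massart.
\emph{Concentration Inequalities}.
Oxford University Press, 2013.

\bibitem{BFPS15}
G.~Braun, S.~Fiorini, S.~Pokutta, and D.~Steurer.
Approximation limits of linear programs (beyond hierarchies).
\emph{Mathematics of Operations Research}, 40(3):756--772, 2015.

\bibitem{CR12}
A.~Chakrabarti and O.~Regev.
An optimal lower bound on the communication complexity of gap-Hamming-distance.
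\emph{SIAM Journal on Computing}, 41(5), 2012.

\bibitem{CLRS16}
S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer.
Approximate constraint satisfaction requires large LP relaxations.
\emph{Journal of the ACM}, 63(4), 2016.

\bibitem{Erdos63}
P.~Erd\H{o}s.
On a problem in graph theory.
\emph{The Mathematical Gazette}, 47:220--223, 1963.

\bibitem{FKPT13}
S.~Fiorini, V.~Kaibel, K.~Pashkovich, and D.~O. Theis.
Combinatorial bounds on nonnegative rank and extended formulations.
\emph{Discrete Mathematics}, 313(1):67--83, 2013. arXiv:1111.0444.

\bibitem{FMPTW15}
S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de~Wolf.
Exponential lower bounds for polytopes in combinatorial optimization.
\emph{Journal of the ACM}, 62(2), 2015.

\bibitem{GLMWZ16}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman.
Rectangles are nonnegative juntas.
\emph{SIAM Journal on Computing}, 45(5), 2016.

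\bibitem{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM Journal on Computing}, 49(4), 2020.

\bibitem{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem{HT21}
P.~Hrube\v{s} and N.~Talebanfard.
On the extension complexity of polytopes separating subsets of the Boolean cube.
arXiv:2105.11996, 2021.

\bibitem{HL19}
H.~Hu and M.~Laurent.
On the linear extension complexity of stable set polytopes for perfect graphs.
\emph{European Journal of Combinatorics}, 80, 2019. arXiv:1706.05496.

\bibitem{HMST24}
Z.~Hunter, A.~Milojevi\'c, B.~Sudakov, and I.~Tomon.
Disjoint pairs in set systems and combinatorics of low rank matrices.
Preprint, 2024.

\bibitem{JK10}
R.~Jain and H.~Klauck.
The partition bound for classical communication complexity and query complexity.
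In \emph{Proceedings of CCC}, 2010.

\bibitem{KMR17}
P.~K. Kothari, R.~Meka, and P.~Raghavendra.
Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs.
In \emph{Proceedings of STOC}, 2017. arXiv:1610.02704.

\bibitem{Razborov92}
A.~A. Razborov.
On the distributional complexity of disjointness.
\emph{Theoretical Computer Science}, 106(2):385--390, 1992.

\bibitem{Rothvoss13}
T.~Rothvo\ss.
Some 0/1 polytopes need exponential size extended formulations.
\emph{Mathematical Programming}, 142:255--268, 2013.

\bibitem{Rothvoss17}
T.~Rothvo\ss.
The matching polytope has exponential extension complexity.
\emph{Journal of the ACM}, 64(6), 2017.

\bibitem{Stanley86}
R.~P. Stanley.
Two poset polytopes.
\emph{Discrete \& Computational Geometry}, 1:9--23, 1986.

\bibitem{Yannakakis91}
M.~Yannakakis.
Expressing combinatorial optimization problems by linear programs.
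\emph{Journal of Computer and System Sciences}, 43(3):441--466, 1991.

\end{thebibliography}

\appendix

\section{Proof of the Concentration Lemma}\label{app:concentration}

We use Bernstein's inequality in the following form. Suppose that independent random variables take values in $[0,B]$, and that their sum has mean at most $B'$. Then the sum deviates from its mean by more than $x$ with probability at most $2\exp\bigl(-x^2/(2BB'+2Bx/3)\bigr)$.

\begin{proof}[Proof of Lemma~\ref{lem:concentration}]
Write $T=\{1,\ldots,r\}$ with $r\le k+1$, and let $\eta=1/(30(k+1))$. We expose the variables one coordinate at a time. Let $\rho_0=\rho$, and for $1\le j\le r$ let
\[
\rho_j(p_{j+1},\ldots,p_r)=\beta^{-1}\sum_{a\in[N]}\xi_{j,a}\,\rho_{j-1}(a,p_{j+1},\ldots,p_r).
\]
Thus $\rho_r$ is the number $\beta^{-r}\sum_p\rho(p)\prod_i\xi_{i,p_i}$ that we want to estimate.

For $T'\subseteq\{j+1,\ldots,r\}$ and $b\in[N]^{T'}$, let $\rho_j[b]$ be the mass under $\rho_j$ of the vectors that agree with $b$, and define $\rho[b]$ likewise. Call stage $j$ \emph{good} if
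\[
\bigl|\rho_j[b]-\rho[b]\bigr|\le j\eta\,N^{-3|T'|/4}\qquad\text{for all such $T'$ and $b$.}
\]
Stage $0$ is good. If stage $r$ is good, then taking $T'=\varnothing$ gives the inequality in the lemma.

Fix the variables of the first $j-1$ coordinates so that stage $j-1$ is good. Since $\rho$ is spread, so is $\rho_{j-1}/2$. Fix $T'$ and $b$ for stage $j$, and put $\omega=N^{-3|T'|/4}$. Then
\[
\rho_j[b]=\sum_{a\in[N]}\xi_{j,a}\,\rho_{j-1}[a,b]/\beta
\]
is a sum of independent variables, where $[a,b]$ also fixes coordinate $j$ to $a$. Each term lies between $0$ and $2\omega N^{-3/4}/\beta\le4\omega N^{-1/4}$. The mean of the sum is $\rho_{j-1}[b]\le2\omega$. By Bernstein's inequality,
\[
\Pr\Bigl[\bigl|\rho_j[b]-\rho_{j-1}[b]\bigr|>\eta\omega\Bigr]\le2\exp\bigl(-\eta^2N^{1/4}/20\bigr).
\]
There are at most $(N+1)^{k+1}$ choices of $(T',b)$ at each of at most $k+1$ stages. So some stage fails to be good with probability at most
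\[
2(k+1)(N+1)^{k+1}\exp\bigl(-\eta^2N^{1/4}/20\bigr),
\]
which is at most $\exp(-N^{1/5})$ for large $N$.
\end{proof}

\end{document}
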